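# Tameness, complements of global dimension three, and Prest's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field. We prove that $\Lambda$ is tame if and only if every module $X$ has a complement $X'$ with $\operatorname{gl.dim}\operatorname{End}(X\oplus X')\le 3$. For wild algebras no uniform bound exists. We also prove Ringel's conjecture that wild algebras are controlled wild. From these results we deduce Prest's conjecture: over a recursive algebraically closed field, the theory of $\Lambda$-modules is decidable if and only if $\Lambda$ is tame.

## 1. Introduction

Throughout, $k$ is algebraically closed, $\Lambda$ is a finite-dimensional $k$-algebra, $D=\operatorname{Hom}_k(-,k)$, and $\tau$ is the Auslander–Reiten translation. Modules are finite-dimensional, except in Theorem C and Section 5.

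The algebra $\Lambda$ is *tame* if its indecomposables of each dimension lie in finitely many families parametrised by the affine line. This includes finite type. It is *wild* if tensoring with a bimodule, free of finite rank over $k\langle x,y\rangle$, gives a functor $\operatorname{mod}k\langle x,y\rangle\to\operatorname{mod}\Lambda$ that preserves indecomposability and reflects isomorphism classes. By Drozd's theorem [D], exactly one of these holds.

Iyama [I1] proved that every module $X$ has a complement $X'$ such that $\operatorname{End}(X\oplus X')$ has finite global dimension. Conde [Co] constructed further such complements from Gabriel–Roiter measures. In both constructions the bound grows with $X$. The optimal bound is Iyama's function [I2]
$$r_\Lambda(X)=\min_{X'}\operatorname{gl.dim}\operatorname{End}_\Lambda(X\oplus X').$$
Its value at $\Lambda\oplus D\Lambda$ is the representation dimension, which Auslander [A] introduced to measure how far an algebra is from finite type. That single value does not separate tame from wild algebras. The function $r_\Lambda$ does.

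**Theorem A.** *If $\Lambda$ is tame, then $r_\Lambda(X)\le3$ for every $X$. If $\Lambda$ is wild, then $r_\Lambda$ is unbounded.*

Together with [A], this says that $\sup r_\Lambda$ is at most $2$ in finite type, is $3$ in infinite tame type, and is $\infty$ in wild type. By [IT], it also follows that the endomorphism algebra of every module over a tame algebra has finite finitistic dimension.

Write $[C]$ for the ideal of maps factoring through $\operatorname{add}C$. The algebra $\Lambda$ is *finitely controlled wild* if there are a faithful exact functor $F\colon\operatorname{mod}k\langle x,y\rangle\to\operatorname{mod}\Lambda$ and a module $C$ such that, for all $V,V'$,
$$\operatorname{Hom}(FV,FV')=F\operatorname{Hom}(V,V')\oplus[C](FV,FV'),\qquad [C](FV,FV')\subseteq\operatorname{rad}(FV,FV').$$

**Theorem B.** *Every wild algebra is finitely controlled wild.*

**Theorem C.** *Let $k$ be recursive. The first-order theory of all $\Lambda$-modules is decidable if and only if $\Lambda$ is tame.*

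Theorem B proves a conjecture of Ringel, and Theorem C proves a conjecture of Prest [P]. Both conjectures are stated in the introduction of [G].

**Previous results.** Chen, Chen, Wen and Xia [CCWX] recently proved that tame algebras have representation dimension at most three. This is the case $X=\Lambda\oplus D\Lambda$ of the first half of Theorem A. Iyama [I2, 4.6.3] showed that $\sup r_\Lambda$ detects the representation type of hereditary algebras.

Controlled wildness was known for various classes of algebras [H]. Drozd announced a general proof in 2007, which to my knowledge has not been published. Gregory and Prest [GP] proved that finitely controlled wild algebras have undecidable theories of modules. Decidability was known for special tame classes, notably tame hereditary algebras (Baur, Prest, Geisler) and tubular algebras (Gregory); see [G].

**Sources of the methods.** For an indecomposable $Z$ put
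$$\mathfrak rZ=\sum_{f\in\operatorname{rad}\operatorname{End}Z}f(Z)\subsetneq Z.$$
Every radical endomorphism of $Z$ factors through $\mathfrak rZ$. This is the first step of Iyama's rejective chain. It is also used in [CCWX] to compare self-extensions. Section 3 was prompted by the comparison in [CCWX] of extensions over an algebra and over a quotient algebra, and it uses the classical five-subspace argument from the theory of matrix problems. Section 2 draws on relative homology [ASo] and quasi-abelian categories [Ru].

We use standard Auslander–Reiten theory [ARS], and the following theorem of Crawley-Boevey [CB, Theorem D].

**(CB)** *Over a tame algebra, all but finitely many indecomposables $N$ of each dimension satisfy $N\cong\tau N$.*

Sets defined by first-order conditions over $k$ are constructible. We use this without comment.

## 2. Stratifying objects and tilting categories

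Let $\mathcal C$ be a Hom-finite additive $k$-category with kernels and cokernels. Put $\mathcal C_M=\mathcal C/[M]$. Call $M$ *stratifying* if composition
$$\operatorname{Hom}(M,N)\otimes_{\operatorname{End}M}\operatorname{Hom}(N',M)\longrightarrow\operatorname{Hom}(N',N)\tag{1}$$
is injective for all $N,N'$. This condition is self-dual.

**Lemma 2.1.**

(a) *$M$ is stratifying if and only if every object has a right $\operatorname{add}M$-approximation with kernel in $\operatorname{add}M$. In that case all right approximations have this property.*

(b) *If $M$ is stratifying and $\operatorname{Hom}(M,f)$ is onto, then the kernel of $f$ is also its kernel in $\mathcal C_M$. The dual holds for cokernels. In particular, $\mathcal C_M$ has kernels and cokernels.*

(c) *If $M$ is stratifying in $\mathcal C$ and $G$ is stratifying in $\mathcal C_M$, then $M\oplus G$ is stratifying in $\mathcal C$.*

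*Proof.* (a) Let $M_0\to N$ be an approximation with kernel $K$. Tensor the exact sequence
$$0\to\operatorname{Hom}(M,K)\to\operatorname{Hom}(M,M_0)\to\operatorname{Hom}(M,N)\to0$$
with $\operatorname{Hom}(N',M)$. This identifies the kernel of (1) with $\mathcal C_M(N',K)$, which vanishes for all $N'$ exactly when $K\in\operatorname{add}M$.

(b) Let $K$ be the kernel of $f\colon N\to N''$. By (1) and right exactness of the tensor product,
$$0\to[M](-,K)\to[M](-,N)\to[M](-,N'')\to0$$
is exact. Hence $0\to\mathcal C_M(-,K)\to\mathcal C_M(-,N)\to\mathcal C_M(-,N'')$ is exact. Any map satisfies the hypothesis after a suitable object of $\operatorname{add}M$ is added to its source.

(c) Apply (a) and (b) to a right $\operatorname{add}(M\oplus G)$-approximation. ∎

Call $\mathcal C$ a *tilting category* if it has objects $P,I$ such that, for every map $f$:

- $f$ is a cokernel if and only if $\operatorname{Hom}(P,f)$ is onto;
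- $f$ is a kernel if and only if $\operatorname{Hom}(f,I)$ is onto.

This notion is self-dual. Call $M$ *good* if it is stratifying and $P\oplus I\in\operatorname{add}M$.

The basic example is $\operatorname{mod}\Lambda$, with $P=\Lambda$ and $I=D\Lambda$. Auslander's lemma [Ri, 4.3] says that, for $r\ge2$, a generator-cogenerator $M$ has $\operatorname{gl.dim}\operatorname{End}M\le r$ if and only if every module has a $\operatorname{Hom}(M,-)$-exact $\operatorname{add}M$-resolution of length at most $r-2$. So **the good modules are the generator-cogenerators $M$ with $\operatorname{gl.dim}\operatorname{End}M\le3$.**

Another example is a torsion class of the form $\operatorname{Fac}X$ over a finite-dimensional algebra $B$. Such a class is generated by a tilting module $P$ over $\bar B=B/\operatorname{ann}X$ [S]. Its kernels are the injections, and its cokernels are the surjections whose module kernel lies in $\operatorname{Fac}X$. Thus it is a tilting category, with this $P$ and $I=D\bar B$.

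**Lemma 2.2.** *For a tilting category $\mathcal C$, the functor $H=\operatorname{Hom}(P,-)$ identifies $\mathcal C$ with a torsion-free class $\operatorname{Sub}(HI)$ of modules over $B=\operatorname{End}P$. This class contains $B$, and kernel–cokernel pairs correspond to short exact sequences.*

*Proof.* Given $N$, take a right $\operatorname{add}P$-approximation $P_0\to N$ with kernel $\Omega$, and then an approximation $P_1\to\Omega$. The sequence $P_1\to P_0\to N\to0$ is right exact in $\mathcal C$ and remains so under $H$. So $H$ is fully faithful, and the assertion about pairs follows.

A submodule of $HN$ is the image of $Hg$ for some $g\colon P^n\to N$. It equals $H(\operatorname{coker}(\ker g))$.

An extension of $HN$ by $HN'$ is given by a map $\Omega\to N'$. The resulting map $\Omega\to P_0\oplus N'$ is a kernel by the criterion involving $I$, and its cokernel realises the extension.

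Finally, every left $\operatorname{add}I$-approximation is a kernel, so every $HN$ embeds in a power of $HI$. ∎

We call this the *torsion-free model* of $\mathcal C$. Dually, $N\mapsto D\operatorname{Hom}(N,I)$ identifies $\mathcal C$ with a torsion class, its *torsion model*.

The class $\operatorname{Sub}(HI)$ is functorially finite and closed under extensions. Hence $\mathcal C$ has almost split maps and almost split sequences [AS]. Write $\tau^{\pm1}$ for the corresponding translations. The factorisation properties of almost split sequences give the usual rule:
$$\text{a short exact sequence is }\operatorname{Hom}(U,-)\text{-exact}\iff\text{it is }\operatorname{Hom}(-,\tau U)\text{-exact}.\tag{2}$$

**Lemma 2.3.** *If $M$ is good, then $\mathcal C_M$ is a tilting category, with distinguished objects $\tau^{-1}M$ and $\tau M$. Each of its kernel–cokernel pairs is represented by a $\operatorname{Hom}(-,M)$-exact short exact sequence of $\mathcal C$.*

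*Proof.* Suppose $\mathcal C_M(\tau^{-1}M,f)$ is onto. We may assume that $\operatorname{Hom}(M,f)$ is onto. Then $f$ is a cokernel in $\mathcal C$, and $\operatorname{Hom}(\tau^{-1}M,f)$ is onto. By (2), the short exact sequence ending with $f$ is $\operatorname{Hom}(-,M)$-exact. By Lemma 2.1(b), it is a kernel–cokernel pair in $\mathcal C_M$.

Conversely, the cokernel in $\mathcal C_M$ of $K\to N$ is the cokernel in $\mathcal C$ of $K\to N\oplus M^0$, where $K\to M^0$ is a left $\operatorname{add}M$-approximation. The resulting short exact sequence is $\operatorname{Hom}(-,M)$-exact, hence $\operatorname{Hom}(\tau^{-1}M,-)$-exact. The criterion for kernels is dual. ∎

**Lemma 2.4.** *Let $Y$ be an object of a tilting category. If $\dim\operatorname{Hom}(Y,N)$ is bounded on indecomposables $N$, then $Y$ is a summand of a stratifying object.*

*Proof.* In the torsion-free model put $\mathcal F=\mathcal C\cap\operatorname{Fac}Y$. Its indecomposables have bounded length. The trace $tN\subseteq N$ of $Y$ is a monic right $\mathcal F$-approximation of $N$. Taking traces in right almost split maps gives right almost split maps in $\mathcal F$.

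An indecomposable $N\in\mathcal F$ has a nonzero map to an indecomposable summand of $tI$. If this map is not an isomorphism, factor it through the right almost split map, choose a summand for which the composite is nonzero, and repeat. By the Harada–Sai lemma we reach an isomorphism after a bounded number of steps. Each step has finitely many possible targets, so $\mathcal F$ has finitely many indecomposables. An additive generator of $\mathcal F$ is stratifying by Lemma 2.1(a). ∎

Call a tilting category *tame* if for any objects $A,A'$ there is a constant $c$ with the following property. For every $n$ and every affine-linear map $k^m\to\operatorname{Hom}(A^n,A'^n)$, $y\mapsto f_y$, the isomorphism class of $\operatorname{coker}f_y$ is constant on some constructible subset of dimension at least $m-cn$. We require the same for kernels.

If $\Lambda$ is tame, then so is $\operatorname{mod}\Lambda$. Indeed, the modules of dimension at most $d$ lie in finitely many families with at most $d$ parameters. Apply the fibre dimension theorem to the set of pairs $(y,z)$ for which $\operatorname{coker}f_y$, or $\ker f_y$, is isomorphic to the member with parameter $z$.

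Tameness passes from $\mathcal C$ to the following tilting categories.

- $\mathcal C_M$ for good $M$. Lift $f_y$ affine-linearly and add $n$ copies of a fixed approximation, as in Lemma 2.3.
- Full subcategories closed under kernels and cokernels.
- Torsion classes $\operatorname{Fac}X$ inside the torsion model. Cokernels are unchanged, and kernels are replaced by the trace of $X$ in them.

## 3. Existence of good objects

**Theorem 3.1.** *Every tame tilting category has a good object.*

*Proof.* We use induction on the dimension of the bimodule $\Theta=\operatorname{Hom}(P,I)$. We may assume $\mathcal C\neq0$, and we work in the torsion-free model.

**Step 1: a maximal subcategory.** Put $\Theta(N)=[N](P,I)$. For a proper sub-bimodule $\Theta'\subset\Theta$, consider the proper subcategory $\{N:\Theta(N)\subseteq\Theta'\}$. Choose such a subcategory $\mathcal C'$ for which $\Theta_0=\sum_{N\in\mathcal C'}\Theta(N)$ has the largest dimension. Then $\mathcal C'=\{N:\Theta(N)\subseteq\Theta_0\}$, and
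$$\Theta=\Theta_0+\Theta(N)\qquad\text{for every }N\notin\mathcal C'.\tag{3}$$
This construction is self-dual.

Let $N\in\mathcal C'$. If $K\to N$ is a kernel, then $K\in\mathcal C'$, because maps $K\to I$ extend to $N$. Dually, every quotient module of $N$ that lies in $\mathcal C$ lies in $\mathcal C'$.

Hence every $N\in\mathcal C$ has a largest submodule $N^\natural$ in $\mathcal C'$, and all maps from $\mathcal C'$ to $N$ land in $N^\natural$. Dually, the inclusion of $\mathcal C'$ has a left adjoint. Let $P'$ be its value at $P$, and put $I'=I^\natural$. Then $\mathcal C'$ is a tame tilting category with distinguished objects $P',I'$. Since $\operatorname{Hom}(P',I')=\operatorname{Hom}(P,I')\subseteq\Theta_0$, induction provides a good object $M$ of $\mathcal C'$.

Let $Q$ be an indecomposable summand of $P$ outside $\mathcal C'$. It is a projective module. Put $J=\operatorname{rad}Q$ and $S=Q/J$.

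**Step 2: $J\in\mathcal C'$.** Let $x_1,\dots,x_r$ span $\operatorname{rad}\operatorname{End}Q$, and put
$$L=\{q\in Q: x_a(q)\in Q^\natural\text{ for all }a\}.$$
The radical acts nilpotently on $Q/Q^\natural\ne0$, so $L\supsetneq Q^\natural$. The map $L\to Q\oplus(Q^\natural)^r$, $q\mapsto(q,(x_aq)_a)$, is the kernel of a map to $Q^r$. Therefore every map $L\to I$ is the sum of a map factoring through $\mathcal C'$ and the restriction of a map $Q\to I$.

Suppose $J\notin\mathcal C'$. By (3), each map $Q\to I$ is a sum of maps factoring through $\mathcal C'$ and composites $Q\to J\to I$. Any map $Q\to J$ sends $L$ into $Q^\natural$. So all maps $L\to I$ factor through $\mathcal C'$. Thus $L\in\mathcal C'$, contradicting $L\supsetneq Q^\natural$.

**Step 3: $\dim\mathcal C'_M(J,N)\le4$ for every indecomposable $N\in\mathcal C'$.** Let $u\colon J\to Y$ be a left $\operatorname{add}I'$-approximation. Every map $J\to I$ lands in $I'$, so $u$ is a kernel.

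The pushout $U=(Q\oplus Y)/J$ lies in $\mathcal C$. The map $Q\to U$ is a kernel, since it is injective with cokernel $Y/J\in\mathcal C$. Hence $U\notin\mathcal C'$. As $U/Y\cong S$, we get $U^\natural=Y$.

We may assume $N\notin\operatorname{add}Y$. Put
$$E=\operatorname{coker}\big(\operatorname{Hom}(Q\oplus Y,N)\to\operatorname{Hom}(J,N)\big).$$
Maps from $Q\oplus Y$ to $N$ factor through $\operatorname{add}(P'\oplus I')$. So it suffices to show $\dim E\le4$.

Suppose $\dim E\geq5$. Since $\operatorname{End}N$ is local, there are $\operatorname{End}N$-submodules $0=E_0\subset\dots\subset E_5$ of $E$ with $\dim E_i=i$. Choose maps $e_i\colon J\to N$ representing elements of $E_i\setminus E_{i-1}$.

Put $V=k^n\oplus k^n$ and $W=(k^n)^5$. For $g=(g_1,\dots,g_5)\in\operatorname{Mat}_n(k)^5$, let $w_g\colon J\otimes W\to N\otimes V$ have the five components $e_i\otimes\binom{1}{g_i}$. Let $L_g$ be the cokernel of
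$$(\mathrm{incl},u,w_g)\colon J\otimes W\longrightarrow (Q\otimes W)\oplus(Y\otimes W)\oplus(N\otimes V).$$
This map is a kernel, so $L_g$ is also its module cokernel. There is an exact sequence of modules
$$0\to K\to L_g\to S\otimes W\to0,\qquad K=(Y\otimes W)\oplus(N\otimes V).$$
Since $L_g/(N\otimes V)=U\otimes W$ and $U^\natural=Y$, we have $K=L_g^\natural$.

An isomorphism $L_g\cong L_{g'}$ therefore induces an automorphism of $K$ and an element $\sigma\in\mathrm{GL}(W)$. The component $\kappa\in\operatorname{End}(N\otimes V)$ of this automorphism is invertible, because $N\notin\operatorname{add}Y$. Comparing the extension classes gives $\kappa w_g=w_{g'}\sigma$ as maps $W\to E\otimes V$.

Now $\kappa$ preserves the subspaces $E_i\otimes V$. It acts on all five successive quotients by the same element $\bar\kappa\in\mathrm{GL}(V)$. In the $i$-th quotient, the image of $w_g$ induces the graph of $g_i$. Hence $\bar\kappa$ carries the graph of $g_i$ to the graph of $g_i'$ for all $i$.

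Thus each isomorphism class in this $5n^2$-dimensional family occupies a set of dimension at most $\dim\mathrm{GL}(V)=4n^2$. For large $n$ this contradicts tameness, applied with $A=J^5$ and $A'=Q^5\oplus Y^5\oplus N^2$.

**Step 4: conclusion.** By Lemmas 2.3, 2.4 and 2.1(c), we can enlarge $M$ to a good object of $\mathcal C'$ having $J$ as a summand. Do this successively for each $Q$. Then carry out the dual construction for each indecomposable summand $Q^*$ of $I$ outside $\mathcal C'$.

The resulting $M$ is stratifying in $\mathcal C$, since an approximation of $N^\natural$ is an approximation of $N$ with the same kernel. In $\mathcal C_M$, all radical maps into any $Q$ vanish, and so do all radical maps out of any $Q^*$. An indecomposable with either property is stratifying directly from (1). Both properties persist in further quotients. By Lemma 2.1(c) we may add all the $Q$ and $Q^*$ one at a time, and we obtain a good object of $\mathcal C$. ∎

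## 4. Complements over tame algebras

In this section $\Lambda$ is tame and $\mathcal C=\operatorname{mod}\Lambda$. Write $M\le M'$ if $M\in\operatorname{add}M'$. For good $M$, call $X$ *$M$-addable* if $M\oplus X\le M'$ for some good $M'$.

Let $\mathbb E_M$ and $\mathbb E^M$ be the subfunctors of $\operatorname{Ext}^1_\Lambda$ consisting of the $\operatorname{Hom}(M,-)$-exact and the $\operatorname{Hom}(-,M)$-exact classes, respectively. Since $M$ is a generator-cogenerator, the Auslander–Reiten formula gives
$$D\mathbb E^M(N,N')\cong\mathcal C_M(N',\tau N),\qquad D\mathbb E_M(N,N')\cong\mathcal C_M(\tau^{-1}N',N).\tag{4}$$

**Lemma 4.1.** *Let $M$ be good, and view $\mathcal A=\mathcal C_M$ in its torsion model, inside $\operatorname{mod}B$. The following modules are $M$-addable:*

(a) *$\tau M\oplus\tau^{-1}M$;*

(b) *any $X$ with $\mathcal A(X,\tau X)=0$ or $\mathcal A(\tau^{-1}X,X)=0$;*

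(c) *any $X$ such that $\mathcal A(X,X)=k$ and $\mathcal A(X,\tau X)$ is spanned by an injective map of $B$-modules.*

*Proof.* By Lemma 2.1(c), it suffices to find a stratifying object of $\mathcal A$ with the given summand. Part (a) follows from Theorem 3.1 and Lemma 2.3.

For the other parts we use two facts. First, Lemma 2.3 and (4) show, for $L\in\mathcal A$, that
$$\mathcal A(L,\tau X)=0\implies\operatorname{Ext}^1_B(X,L)=0.$$
Second, let $\mathcal G=\operatorname{Fac}T\subseteq\mathcal A$ be a torsion class. It has a good object $G$ by Theorem 3.1, and $\operatorname{add}G$ contains all Ext-projectives of $\mathcal G$. A right $\operatorname{add}G$-approximation of an object of $\mathcal G$ is a cokernel in $\mathcal G$, so its module kernel lies in $\operatorname{add}G$. Approximating torsion submodules shows that $G$ is stratifying in $\mathcal A$.

(b) If $\mathcal A(X,\tau X)=0$, then $\operatorname{Ext}^1_B(X,\operatorname{Fac}X)=0$. So $\operatorname{Fac}X$ is a torsion class in which $X$ is Ext-projective, and the second fact applies. The other case is dual.

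(c) Put $\mathcal G=\{L\in\operatorname{Fac}X:\operatorname{Hom}_B(L,X)=0\}$. Since $\operatorname{End}_BX=k$, every nonzero map from an object of $\operatorname{Fac}X$ to $X$ splits. So every object of $\operatorname{Fac}X$ has the form $X^a\oplus L$ with $L\in\mathcal G$.

The trace of $X$ in $\tau X$ is isomorphic to $X$. Hence $\mathcal A(\mathcal G,\tau X)=0$, and so $\operatorname{Ext}^1_B(X,\mathcal G)=0$. It follows that $\mathcal G$ is a torsion class.

Let $B\to X^e$ be given by a $k$-basis of $X$, and let $T$ be its cokernel. For every $B$-module $L$,
$$\operatorname{Hom}_B(T,L)=\ker\big(\operatorname{Hom}_B(X,L)\otimes_kX\to L\big).\tag{5}$$
Taking $L=X$ shows that $T\in\mathcal G$. Now let $L\in\mathcal G$. The evaluation map in (5) is onto, so every map $B\to L$ factors through $X^e$. Together with $\operatorname{Ext}^1_B(X,L)=0$, this gives $\operatorname{Ext}^1_B(T,L)=0$.

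The kernel in (5) is contained in $[T](X,L)\otimes X$. Thus $L$ maps onto $(\operatorname{Hom}_B(X,L)/[T](X,L))\otimes X$, which must be zero. So every map $X\to L$ factors through $\operatorname{add}T$. In particular $\mathcal G=\operatorname{Fac}T$.

Take a good object $G$ of $\mathcal G$; then $T\in\operatorname{add}G$. Given $N\in\mathcal A$, write the trace of $X$ in $N$ as $X^a\oplus L$ with $L\in\mathcal G$. Let $G_0\to L$ be a right $\operatorname{add}G$-approximation. Then $X^a\oplus G_0\to N$ is a right $\operatorname{add}(X\oplus G)$-approximation with kernel in $\operatorname{add}G$. Hence $X\oplus G$ is stratifying. ∎

### Families

Let $M$ be good and $M_0,M_1\in\operatorname{add}M$. Let $\mathcal U\subseteq\operatorname{Hom}(M_1,M_0)$ consist of those $f$ that give a $\operatorname{Hom}(M,-)$-exact short exact sequence
$$0\to M_1\xrightarrow{f}M_0\to N_f\to0.$$
By (2), this means that $\operatorname{Hom}(f,D\Lambda\oplus\tau M)$ is onto, so $\mathcal U$ is open. We call $(N_f)_{f\in\mathcal U}$ an *$M$-family*. Every module belongs to one. The spaces $\operatorname{Hom}(M,N_f)$ and $\operatorname{Hom}(N_f,D\Lambda\oplus\tau M)$ have constant dimension and form vector bundles over $\mathcal U$. For every $N'$ there is an exact sequence
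$$0\to\operatorname{Hom}(N_f,N')\to\operatorname{Hom}(M_0,N')\to\operatorname{Hom}(M_1,N')\to\mathbb E_M(N_f,N')\to0.\tag{6}$$

By uniqueness of minimal approximations, the isomorphism classes in the family are the orbits of $\operatorname{Aut}M_0\times\operatorname{Aut}M_1$. The stabiliser of $f$ is open in the kernel of the linear map $(a,b)\mapsto af-fb$. So the image of this map is the tangent space to the orbit. By (6), its cokernel is $\mathbb E_M(N_f,N_f)$. Thus the orbit has codimension
$$e(f)=\dim\mathbb E_M(N_f,N_f).$$

**Lemma 4.2.** *Let $\mathcal V\subseteq\mathcal U$ be nonempty and open.*

(a) *Suppose $e(f)=e$ is constant on $\mathcal V$, and each $N_f$ with $f\in\mathcal V$ is the sum of an indecomposable and a module in $\operatorname{add}M$. Then $e\le1$.*

(b) *There is $f\in\mathcal V$ such that every indecomposable summand of $N_f$ is $M$-addable.*

*Proof.* (a) These modules lie in finitely many one-parameter families. By the fibre dimension theorem, some isomorphism class has codimension at most one in $\mathcal V$.

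(b) Use induction on $\dim N_f$. Suppose some $N_f$ with $f\in\mathcal V$ decomposes. Then $f\cong f'\oplus f''$, where $f'$ and $f''$ belong to $M$-families of smaller modules. By induction the suitable members are dense in both families. So the sum of some suitable pair lies in $\mathcal V$.

Otherwise all these $N_f$ are indecomposable. Shrink $\mathcal V$ so that $e$ is constant. If $e=0$, apply (4) and Lemma 4.1(b). If $e=1$, there are infinitely many orbits, and by (CB) some $N_f$ is isomorphic to $\tau N_f$. Then $\mathcal C_M(N_f,N_f)=k$ by (4), and Lemma 4.1(c) applies. ∎

Good modules exist by Theorem 3.1. The next theorem therefore proves the tame half of Theorem A.

**Theorem 4.3.** *Every module is $M$-addable for every good $M$.*

*Proof.* Take a counterexample $(X,M)$ with $\dim X$ minimal. Then $X$ is indecomposable, since summands can be added successively. The pair remains a counterexample if $M$ is replaced by a larger good module. By minimality we may assume $\mathfrak rX\le M$. Thus $[M](X,X)=\operatorname{rad}\operatorname{End}X$.

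Enlarge $M$ so that $L=\mathbb E_M(X,X)\cap\mathbb E^M(X,X)$ has the least possible dimension. Enlarge it once more to contain the translates $\tau^{\pm1}$ of the previous module. By (2) and minimality,
$$\mathbb E_{M'}(X,X)=\mathbb E^{M'}(X,X)=L\qquad\text{for every good }M'\ge M.\tag{7}$$
Put $\mathcal A=\mathcal C_M$, viewed in its torsion model. By (4), $\mathcal A(X,\tau X)\cong DL$. So $L\ne0$ by Lemma 4.1(b).

Let $\ell(N)=\dim\mathcal A(N,\tau M)$, the dimension of $N$ in the torsion model. Fix a good $M'\ge M\oplus\tau^{-1}M$. Along any $M'$-family, the spaces
$$\operatorname{Hom}(M,N_f),\qquad\operatorname{Hom}(N_f,M),\qquad\operatorname{Hom}(N_f,\tau M)$$
form vector bundles. The function $\ell$ is also constant along the family. Indeed, if $0\to G_1\to G_0\to\tau M\to0$ is an $\operatorname{add}M$-approximation sequence, then
$$\dim[M](N,\tau M)=\dim\operatorname{Hom}(N,G_0)-\dim\operatorname{Hom}(N,G_1).$$

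**Step 1: $\dim L=1$.** Put $X=X_{f_0}$ in an $M'$-family $(X_f)$, with $f\colon M_1\to M_0$. Near $f_0$, semicontinuity gives
$$\dim[M](X_f,X_f)\ge\dim\operatorname{End}X-1,\qquad\dim\operatorname{End}X_f\le\dim\operatorname{End}X.$$
Since $\ell(X_f)=\ell(X)>0$, the identity of $X_f$ is not in $[M]$. Hence both inequalities are equalities, and $\mathcal A(X_f,X_f)=k$. So $X_f$ is the sum of an indecomposable $X'_f$ and a module in $\operatorname{add}M$.

By (6), $\dim\mathbb E_{M'}(X_f,X_f)=\dim L$ near $f_0$. Lemma 4.2(a) now shows that $L=k\xi$ for some $\xi\ne0$.

**Step 2: a line through $X$.** Choose $g\colon M_1\to M_0$ whose composite with $M_0\to X$ represents $\xi$. Write $X_t$ and $X_t'$ for the modules belonging to $f_0+tg$. Let $\xi_t\in\mathbb E_{M'}(X_t,X_t)$ be the class represented by $g$.

Restrict $t$ to a neighbourhood of $0$ on which Step 1 applies and $\xi_t\ne0$. There the line is transverse to the orbits, so it meets each orbit in finitely many points. By (CB), after deleting finitely many nonzero values of $t$, we have $X_t'\cong\tau X_t'$ and $X_t'\notin\operatorname{add}M'$ for all $t\ne0$.

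For such $t$, the almost split sequence of $X_t'$ is $\operatorname{Hom}(M',-)$-exact. It therefore spans $\mathbb E_{M'}(X_t,X_t)=k\xi_t$. Its pushout along any map that is not a split monomorphism vanishes. Consequently,
$$t\ne0,\quad v\colon X_t\to N,\quad v_*\xi_t\ne0\quad\implies\quad\ell(N)\ge\ell(X_t')=\ell(X).\tag{8}$$

**Step 3: a smaller module that detects $\xi$.** Let $\varphi$ span $\mathcal A(X,\tau X)$. By Lemma 4.1(c), it is not injective in the torsion model. Factor it there through its image as
$$X\xrightarrow{v}S\xrightarrow{w}\tau X,$$
and represent $S,v,w$ in $\operatorname{mod}\Lambda$. Then $\ell(S)<\ell(X)$.

Since $w$ is monic and $v$ is epic in $\mathcal A$, we have $\mathcal A(X,S)=kv$ and $\mathcal A(S,\tau X)=kw$. The Auslander–Reiten pairing satisfies $\langle v_*\xi,w\rangle=\langle\xi,\varphi\rangle\ne0$. Moreover $\mathbb E_{M'}(X,S)\subseteq\mathbb E^M(X,S)$, and the latter is one-dimensional by (4). Thus
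$$\mathbb E_{M'}(X,S)=k\,v_*\xi\neq0.$$

**Step 4: nearby modules also detect $\xi$.** Put $S=S_{s_0}$ in an $M'$-family $(S_s)$. Consider the map of vector bundles
$$\alpha(t,s)\colon\operatorname{Hom}(M_0,S_s)\to\operatorname{Hom}(M_1,S_s),\qquad a\mapsto a(f_0+tg).$$
By (6), its kernel is $\operatorname{Hom}(X_t,S_s)$ and its cokernel is $\mathbb E_{M'}(X_t,S_s)$. The map from kernel to cokernel induced by $\partial\alpha/\partial t$ is $v'\mapsto v'_*\xi_t$.

Both $\operatorname{Hom}(X_t,M)$ and $\operatorname{Hom}(M,S_s)$ are vector bundles. So a basis of $[M](X,S)$ extends, near $(0,s_0)$, to independent sections of $\ker\alpha$. Restrict $\alpha$ to a complementary subbundle that is independent of $t$ and contains $v$ at $s_0$. At $(0,s_0)$ the restriction has one-dimensional kernel and one-dimensional cokernel. It is therefore given locally by a square matrix. Let $h(t,s)$ be its determinant.

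At a zero of $h$, the derivative $\partial h/\partial t$ is nonzero exactly when the matrix has corank one and its $t$-derivative induces a nonzero map from kernel to cokernel. By Step 3,
$$h(0,s_0)=0,\qquad\frac{\partial h}{\partial t}(0,s_0)\ne0.$$
Shrink the neighbourhood so that $\partial h/\partial t$ vanishes nowhere. At each zero $(t,s)$ of $h$ there is then a map $v'\colon X_t\to S_s$ with $v'_*\xi_t\ne0$. Since $\ell(S_s)=\ell(S)<\ell(X)$, statement (8) forces $t=0$.

The zero set of $h$ is a nonempty hypersurface. It must therefore contain $(0,s)$ for all $s$ in a nonempty open set. By Lemma 4.2(b), choose such an $s$ for which all indecomposable summands of $S_s$ are $M'$-addable. One of these summands, say $Z$, admits a map $v'\colon X\to Z$ with $v'_*\xi\ne0$. For a good $M''\ge M'\oplus Z$ we obtain $\xi\notin\mathbb E^{M''}(X,X)$. This contradicts (7). ∎

## 5. Tame algebras have decidable theories of modules

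Let $k$ be recursive and $\Lambda$ tame. In this section $N$ denotes an arbitrary $\Lambda$-module.

By the Baur–Monk theorem (see [G, §2]), it suffices to decide, for given pp-pairs $\Phi$ and $\Psi$, whether
$$\Phi(N)=0\implies\Psi(N)=0\qquad\text{for all }N.\tag{9}$$
Here pp-pairs are viewed as functors, and finitely many vanishing hypotheses are combined by taking a direct sum. The true instances of (9) are recursively enumerable, by enumerating proofs. We give an effectively checkable certificate for each false instance.

From free realisations of the pp-formulas one computes an exact sequence $A\to A'\to A''\to0$ of finite-dimensional modules such that
$$0\to\operatorname{Hom}(A'',-)\to\operatorname{Hom}(A',-)\to\operatorname{Hom}(A,-)\to\Phi\to0$$
is exact. Do the same for $\Psi$. By Theorem 4.3, some good module $M$ has all six modules in $\operatorname{add}M$. We can find one by enumeration, since the condition $\operatorname{gl.dim}\operatorname{End}M\le3$ is decidable.

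Put $\Gamma=\operatorname{End}M$. Let $\mathcal X$ be the class of finite-dimensional left $\Gamma$-modules of projective dimension at most two. It is closed under extensions. **Since $\operatorname{gl.dim}\Gamma\le3$, it is also closed under submodules.**

For $W\in\mathcal X$, write
$$h_N=\operatorname{Hom}(M,N),\qquad W(N)=h_N\otimes_\Gamma W.$$
The $\Gamma$-modules $W_\Phi=\Phi(M)$ and $W_\Psi=\Psi(M)$ lie in $\mathcal X$. They satisfy $W_\Phi(N)=\Phi(N)$ and $W_\Psi(N)=\Psi(N)$.

Call a nonempty class $\mathcal W\subseteq\mathcal X$ *Serre* if, in every short exact sequence with all terms in $\mathcal X$, the middle term lies in $\mathcal W$ exactly when both end terms do. An injective copresentation of $N$ exhibits $h_N$ as a second syzygy. Hence $\operatorname{Tor}_1^\Gamma(h_N,\mathcal X)=0$, and
$$\mathcal W_N=\{W\in\mathcal X:W(N)=0\}$$
is Serre.

**Lemma 5.1.** *If $\mathcal W$ is Serre and $W_0\in\mathcal X\setminus\mathcal W$, there is $N$ with $\mathcal W\subseteq\mathcal W_N$ and $W_0(N)\ne0$.*

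*Proof.* For any $\Gamma$-module $Y$, let $tY$ be the sum of the images of all maps from $\mathcal W$ to $Y$. Consider an exact sequence $0\to Y\to Y'\to X\to0$, where $tY=0$ and $X$ is a direct sum of modules in $\mathcal X$.

Let $W\to Y'$ be a map with $W\in\mathcal W$, and let $W_1$ be the kernel of $W\to X$. Since $W/W_1\in\mathcal X$, both $W_1$ and $W/W_1$ lie in $\mathcal W$. So the induced map $W_1\to Y$ is zero. Thus $tY'$ is a directed union of modules in $\mathcal W$, and $tY'\cap Y=0$.

Furthermore, $t(Y'/tY')=0$. Indeed, a map $W\to Y'/tY'$ lifts to $Y'/W'$ for some submodule $W'\subseteq tY'$ in $\mathcal W$. The pullback of this lift along $Y'\to Y'/W'$ is an extension of $W$ by $W'$. It lies in $\mathcal W$, so it maps into $tY'$.

The case $Y=0$ shows that $Y_0=W_0/tW_0$ is nonzero and has $tY_0=0$. Given $Y_n$, form the universal extension $Y_n'$ of a direct sum of modules in $\mathcal X$ by $Y_n$, which kills all classes in $\operatorname{Ext}^1(\mathcal X,Y_n)$. Put $Y_{n+1}=Y_n'/tY_n'\supseteq Y_n$. The union $Y$ of these modules satisfies
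$$\operatorname{Ext}^1(\mathcal X,Y)=0,\qquad\operatorname{Hom}(\mathcal W,Y)=0,\qquad\operatorname{Hom}(W_0,Y)\ne0.$$

Since $\mathcal X$ is closed under syzygies, $\operatorname{Tor}_i^\Gamma(DY,\mathcal X)=0$ for all $i\ge1$. Put $N=DY\otimes_\Gamma M$. A minimal projective presentation $P_1\to P_0\to M\to0$ gives an exact sequence of projective $\Gamma$-modules
$$0\to\Gamma\to\operatorname{Hom}(P_0,M)\to\operatorname{Hom}(P_1,M),\tag{10}$$
whose cokernel lies in $\mathcal X$. Tensoring with $DY$ gives an exact sequence $0\to DY\to\operatorname{Hom}(P_0,N)\to\operatorname{Hom}(P_1,N)$. So the natural map $DY\to h_N$ is an isomorphism. Hence $W(N)\cong D\operatorname{Hom}(W,Y)$ for all $W\in\mathcal X$, which proves the lemma. ∎

Put $E=D\Lambda\oplus\tau M$ and $C=Dh_E$. The module $C$ is the sum of the projective $\Gamma$-module $M$ and the cokernel in (10). Hence $C\in\mathcal X$.

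**Lemma 5.2.** *We have $\mathcal X=\operatorname{Sub}C$. For every $N$ and $d$, the $d$-dimensional modules in $\mathcal W_N$ form a constructible subset of the module variety of $\Gamma$.*

*Proof.* The universal map from $N$ to a product of copies of $E$ is injective. The resulting short exact sequence is $\operatorname{Hom}(-,\tau M)$-exact. It is therefore $\operatorname{Hom}(M,-)$-exact, because (2) also holds for sequences of arbitrary modules. By the Tor vanishing above,
$$W(N)\longrightarrow\prod_{g\colon N\to E}W(E)\quad\text{is injective for all }W\in\mathcal X.\tag{11}$$
Taking $N=M$ shows that the $\Gamma$-linear map $W\to\operatorname{Hom}_k(h_E,W(E))$ is injective. Its target is a power of $C$. So $\mathcal X=\operatorname{Sub}C$.

The $d$-dimensional modules in $\mathcal X$ thus form a constructible set. Write it as a finite union of irreducible affine subvarieties $\operatorname{Spec}R$. It suffices to show that the vanishing of $W(N)$ is constant on each of them.

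Let $\mathbf W$ be the tautological $\Gamma\otimes R$-module, with fibres $W_x$. The module $h_E$ has projective dimension at most one, and $\operatorname{Tor}_1(h_E,W_x)=0$. Hence $\dim W_x(E)$ is constant, so $h_E\otimes_\Gamma\mathbf W$ is a finitely generated projective $R$-module.

Suppose $W_x(N)=0$ at one point $x$. For any $g\colon N\to E$, the image $Z$ of $h_N\otimes\mathbf W\to h_E\otimes\mathbf W$ satisfies $Z=\mathfrak m_xZ$. It is finitely generated and torsion-free, so $Z=0$ by Nakayama's lemma. Therefore $W_y(g)=0$ for all $y$ and $g$. By (11), $W_y(N)=0$ for all $y$. ∎

Put $b=\dim C$ and $c=\max(2b^3,\dim W_\Phi,\dim W_\Psi)$.

**Lemma 5.3.** *Let $\mathcal S$ be a nonempty class of modules in $\mathcal X$ of dimension at most $c$. Suppose it satisfies the Serre condition for sequences whose middle term has dimension at most $c$. Then $\mathcal S$ is the class of modules of dimension at most $c$ in some Serre class.*

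*Proof.* Call a nonzero module in $\mathcal X$ *minimal* if it has no proper nonzero quotient in $\mathcal X$. A minimal module embeds in $C$, so it has dimension at most $b$. Every module in $\mathcal X$ is filtered by minimal ones.

Let $\mathcal W$ consist of the modules filtered by minimal modules in $\mathcal S$. It is closed under extensions, and its members of dimension at most $c$ are exactly those of $\mathcal S$.

Let $U\subseteq W$ with $W\in\mathcal W$ and $W/U\in\mathcal X$. We prove that $U,W/U\in\mathcal W$ by induction on $\dim W$. We may assume $\dim W>c$. By filtering $U$ and using induction, we may also assume that $U$ is minimal.

Choose a minimal submodule $S\subseteq W$ with $S,W/S\in\mathcal W$. Since $W\in\operatorname{Sub}C$,
$$\dim\operatorname{Hom}(W,C)\ge\frac{\dim W}{b}>2b^2\ge\dim\operatorname{Hom}(U+S,C).$$
So some nonzero map $W\to C$ vanishes on $U+S$. Let $V\subsetneq W$ be its kernel; then $W/V\in\mathcal X$.

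Induction applied to $W/S$ gives $V/S,W/V\in\mathcal W$, and hence $V\in\mathcal W$. Induction applied to $V$ gives $U,V/U\in\mathcal W$. Therefore $W/U\in\mathcal W$. ∎

Define a *certificate* to be an isomorphism-closed class $\mathcal S$ as in Lemma 5.3 that contains $W_\Phi$, does not contain $W_\Psi$, and is given by constructible subsets of the module varieties in dimensions at most $c$.

If (9) fails at $N$, then $\mathcal W_N$ provides a certificate by Lemma 5.2. Conversely, if a certificate exists, then (9) fails by Lemmas 5.3 and 5.1.

Constructible sets can be enumerated. Being a certificate is a first-order statement about $k$ with explicit parameters, so it is decidable by quantifier elimination. Thus the false instances of (9) are also recursively enumerable. This proves that **the theory of $\Lambda$-modules is decidable when $\Lambda$ is tame.**

## 6. Wild algebras

Now let $\Lambda$ be wild.

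For an indecomposable $Y$, let $Y\to Y'$ be the minimal left almost split map and $Y''$ its cokernel. The multiplicity of $Y$ as a summand of a module $N$ is
$$\dim\operatorname{Hom}(Y,N)-\dim\operatorname{Hom}(Y',N)+\dim\operatorname{Hom}(Y'',N).\tag{12}$$
For a module $U$, let $U^+$ be the sum of the modules $Y\oplus Y'\oplus Y''$ over the indecomposable summands $Y$ of $U$.

**Lemma 6.1.** *There is an indecomposable $Z$ such that, with $U=\mathfrak rZ$, the space $\operatorname{Ext}^1(Z,Z)$ contains three independent classes that are both $\operatorname{Hom}(U^+,-)$-exact and $\operatorname{Hom}(-,U)$-exact.*

*Proof.* Suppose not. Fix a module $U$ and integers $d,s$. In the variety of $d$-dimensional modules, let $\Sigma$ be the constructible set of indecomposables $Z$ with $\mathfrak rZ\cong U$ and with orbit of dimension $s$.

Partition $\Sigma$ into finitely many reduced locally closed subvarieties on which $\operatorname{Hom}(U^+,Z)$ and $\operatorname{Hom}(Z,U)$ have constant dimension. These spaces then form vector bundles. So all maps $U^+\to Z$ and $Z\to U$ extend along any first-order deformation tangent to the subvariety. This says that the corresponding self-extension has both exactness properties.

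The map from the tangent space to $\operatorname{Ext}^1(Z,Z)$ has kernel of dimension at most $s$. By assumption its image has dimension at most two. Hence
$$\dim\Sigma\le s+2.\tag{13}$$

We claim that the modules of dimension at most $d$ are all represented in a constructible set of dimension at most $2d$. Use induction on $d$. The possible modules $U=\mathfrak rZ$ are represented in a set of dimension at most $2(d-1)$. By (13), the $d$-dimensional indecomposables with orbit dimension $s$ form a set of dimension at most $s+2d$. By Rosenlicht's theorem on generic quotients and noetherian induction, some constructible subset of dimension at most $2d$ meets all their orbits. Decomposable modules are covered by direct sums of the families already obtained. This proves the claim.

Wildness gives a constant $r$ and, for each $n$, a family of $rn$-dimensional modules over $\operatorname{Mat}_n(k)^2$ whose isomorphism classes are the conjugacy classes. These have dimension at most $n^2$. By the claim and the fibre dimension theorem, one of them has dimension at least $2n^2-2rn$. This is impossible for $n>2r$. ∎

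**Proof of Theorem B.** Take $Z$, $U$ and independent classes $\xi_0,\xi_1,\xi_2$ as in Lemma 6.1. Let $\rho\colon\Lambda\to\operatorname{End}_kZ$ be the action, and let $\delta_j$ be a derivation representing $\xi_j$. For a $k\langle x,y\rangle$-module $V$, let $\Lambda$ act on $FV=(Z\otimes V)^2$ by
$$\begin{pmatrix}\rho\otimes1&\delta_0\otimes1+\delta_1\otimes x+\delta_2\otimes y\\0&\rho\otimes1\end{pmatrix}.$$
The functor $F$ is faithful and exact. The sequence
$$0\to Z\otimes V\xrightarrow{i}FV\xrightarrow{p}Z\otimes V\to0$$
has class $\xi_V=\xi_0\otimes1+\xi_1\otimes x+\xi_2\otimes y$. It is exact under $\operatorname{Hom}(U^+,-)$ and under $\operatorname{Hom}(-,U)$.

Radical endomorphisms of $Z$ factor through $U$, so they annihilate each $\xi_j$ on both sides. The pullback of $\xi_V$ along $p$ and its pushout along $i$ vanish. Comparing coefficients of $\xi_0$ therefore shows that
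$$p\psi\text{ is radical for every }\psi\colon Z\to FV,\qquad\psi i\text{ is radical for every }\psi\colon FV\to Z.\tag{14}$$
We check that $C=U\oplus Z$ controls $F$.

*The two spaces span.* Let $\psi\colon FV\to FV'$. By (14), $p\psi i$ factors through $\operatorname{add}U$. Extend the first factor along $i$ and lift the second along $p$. After subtracting the resulting element of $[U]$, we may assume $p\psi i=0$.

Then $\psi$ induces maps on the submodule and on the quotient. Modulo the radical, write these as $1\otimes a$ and $1\otimes a'$. Compatibility with the extension classes gives $a=a'$, $ax=xa$ and $ay=ya$. Subtract $F(a)$. Now $\psi i$ factors through $\operatorname{add}U$, so subtracting another element of $[U]$ makes $\psi i=0$. What remains factors through $p$ and lies in $[Z]$.

*The sum is direct.* Let $Z_0\ne0$ be the common kernel of the radical endomorphisms of $Z$. Every map $Z\to U\subsetneq Z$ kills $Z_0$. By (14), every map in $[C](FV,FV')$ therefore kills $i(Z_0\otimes V)$. The map $F(a)$ does so only if $a=0$.

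*The controlling maps are radical.* It suffices to show that $FV$ has no indecomposable summand in $\operatorname{add}C$. Summands of $U$ are excluded by (12) and $\operatorname{Hom}(U^+,-)$-exactness, since they do not occur in $Z\otimes V$. By (14), every map $Z\to FV$ factors through $i$ modulo $[U]$. Using (14) again, every composite $Z\to FV\to Z$ is radical. This excludes $Z$. ∎

**Proof of Theorem C.** Section 5 treats tame algebras. Gregory and Prest [GP] proved that the theory of modules over a finitely controlled wild algebra is undecidable. By Theorem B and Drozd's theorem, this applies to every algebra that is not tame. ∎

**Proof of the wild half of Theorem A.** Let $B$ be the exterior algebra on $n\ge2$ generators. Rouquier [Ro] proved that its stable module category has dimension $n-1$. That is, no object generates this category using sums, summands, shifts and fewer than $n-1$ cones.

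The category $\operatorname{mod}B$ embeds fully and exactly in $\operatorname{mod}k\langle x,y\rangle$. So there is a faithful exact functor $F=T\otimes_B-$ from $\operatorname{mod}B$ to $\operatorname{mod}\Lambda$ that reflects isomorphism classes. Let $G=\operatorname{Hom}_\Lambda(T,-)$ be its right adjoint.

The unit $N\to GFN$ becomes a split monomorphism under $F$. Hence it is injective, and $GFN\cong N\oplus(GFN/N)$. Thus every $B$-module $N$ is a summand of $GFN$.

Suppose $M\ge T\oplus\Lambda\oplus D\Lambda$ and $\operatorname{gl.dim}\operatorname{End}M\le r$, where $r\geq2$. By Auslander's lemma, $FN$ has a $\operatorname{Hom}(M,-)$-exact $\operatorname{add}M$-resolution of length at most $r-2$. It remains exact under $G$. So $GM$ generates the stable category of $B$ using at most $r-2$ cones, and Rouquier's theorem gives
$$r_\Lambda(T\oplus\Lambda\oplus D\Lambda)\ge n+1.$$
Since $n$ is arbitrary, $r_\Lambda$ is unbounded. ∎
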